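# Characters and ideals of simple locally finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an infinite simple locally finite group. We prove that if $G$ is countable and is not finitary over a finite field, then every indecomposable character $\chi\neq1$ is induced from a proper invariant random subgroup. Consequently, a countable simple locally finite group has a non-obvious character if and only if it has a non-obvious invariant random subgroup. We also determine, for $G$ of any cardinality, when $\mathbb CG$ has a two-sided ideal other than $0$, the augmentation ideal and $\mathbb CG$. This answers Kaplansky's question for complex group algebras of locally finite groups. In particular, the groups of $p$-type have only the three obvious ideals and, when countable, only the two obvious indecomposable characters.

## 1. Introduction

**1.1. A definition of the groups.** Throughout, $G$ is an infinite simple group in which every finite subset generates a finite subgroup. We use two classical facts (see [KW], [Z2]). By Kegel's lemma, every finite subgroup $F$ lies in a finite subgroup having a simple quotient into which $F$ embeds. By Malcev's theorem, $G$ is not locally solvable. So $G$ is generated by the conjugates of a finite perfect subgroup, and every finite subset of $G$ lies in a finite perfect subgroup.

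**Definition 1.** $G$ is *finitary* if it has a faithful linear representation on a space $V$ such that $[V,g]=(g-1)V$ is finite-dimensional for every $g$. We write $G\in\mathfrak F$ if such a representation exists over a finite field.

The class $\mathfrak F$ contains the infinite alternating groups and the finitary classical groups over finite fields.

**Definition 2.** An *alternating section* is a finite subgroup $L\le G$ together with an action on a finite set $\Omega$, $|\Omega|\ge5$, which induces $\mathrm{Alt}(\Omega)$. The group $G$ *has an alternating cover* if every finite subgroup $F$ lies in an alternating section and acts faithfully in it. The cover is *non-regular* if, for some fixed finite subgroup $E$ and all $F\ge E$, the sections can be chosen so that $E$ has no regular orbit on $\Omega$.

A finitary $G$ is a group of Lie type, an alternating group or a finitary classical group, the fields being locally finite [HS], [T1], [H]. Hence it is a directed union of finite quasisimple subgroups. Suppose instead that $G$ is not finitary and has no alternating cover. Then, by Meierfrankenfeld [M, Theorem A], $G$ is of *$p$-type* for some prime $p$: it is a directed union of finite subgroups $L$ such that $L/O_p(L)$ is a central product of quasisimple classical groups in characteristic $p$. We need only the following consequence, and only for Theorem 8(b).

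> **(S)** If $G$ has no alternating cover, then every finite subset lies in a finite subgroup whose quotient by the solvable radical is a direct product of nonabelian simple groups.

**1.2. The results.** Thoma [Th] found the indecomposable characters of the infinite symmetric group. Dudko and Nessonov [DN] extended his list to the wreath products $\Gamma\wr\mathfrak S_\infty$. Their formula can be read as follows: colour the points of $\mathbb N$ independently, take a tensor product character of the stabilizer of the colouring, extend it by zero, and average. Vershik [V] suggested that the characters of a wide class of locally finite groups come from measure-preserving actions.

For simple groups this has been studied family by family. Linear and finitary groups are treated in [Sk], [PT], [AL]. Limits of alternating groups and of their products are treated in [LP3], [DuM1], [TT], [T2], [DuM2]. In these works the finite subgroups are known explicitly. Here we treat all simple locally finite groups at once (Theorems 7 and 8).

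A parallel question goes back to Kaplansky (see [BHPS]): when is the augmentation ideal the only nonzero proper ideal of a group algebra? Zalesskii made it a programme for locally finite groups [Z1], [Z2]. Hartley and Zalesskii [HZ] related ideals to confined subgroups. Finitary groups and groups with an alternating cover were studied further in [DeM], [LP1], [LP2]. As far as we know, the case of general groups of $p$-type was open. Theorem 9 gives the answer over $\mathbb C$ in all cases, with one proof.

The approximation by finite subgroups is that of Vershik–Kerov [VK] and Zalesskii. The ultraproduct in Lemma 14 follows J. Hall. The passage from confined subgroups to ideals is the idea of [HZ], and the use of regular orbits comes from [Z1]. The Poisson construction in Proposition 13 is modelled on [TT]. We use the classification of finite simple groups and the character bounds of [G], [LST], [R]. The main new step is the analysis of *arbitrary* primitive finite groups in Section 4.

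For groups with an alternating cover, Theorem 7 is a reduction to random subgroups and their characters. It is not an explicit list of parameters.

**1.3. The basic definitions.**

**Definition 3.** A *character* of a group is a central positive definite function equal to $1$ at the identity. It is *indecomposable* if it is an extreme point of the set of characters, that is, if its GNS representation is a factor representation. We call $G$ *rigid* if every character is a convex combination of $1$ and the regular character $\delta_e$.

**Definition 4.** Let $G$ be countable. An *invariant random subgroup* (IRS) is a random subgroup whose law is invariant under conjugation. It is *trivial* if it equals $\{1\}$ or $G$ almost surely. An *invariant random pair* is a random pair $(H,\theta)$ with conjugation-invariant law, where $H\le G$ and $\theta$ is a character of $H$ extended by zero to $G$. The function
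$$\chi(g)=\mathbb E\,\theta(g)\tag{1.1}$$
is positive definite and central. We call it the character *induced* from the pair.

The pairs form a compact subset of $\{0,1\}^G\times\mathbb C^G$. If $\theta=1_H$, then (1.1) is the *permutation character* $\mathbb P(g\in H)$.

**Definition 5.** An ideal of $\mathbb CG$ is *nontrivial* if it is two-sided and differs from $0$, from $\mathbb CG$ and from the augmentation ideal. A subgroup $K\le G$ is *confined* if some finite subgroup $E$ has no regular orbit on $G/K$.

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. For a finite-dimensional unitary representation $\tau$ we put $\hat\tau=\operatorname{tr}\tau/\dim\tau$. The function $|\hat\tau|$ also makes sense for projective representations. The *proportion* of points of a finite set fixed by $g$ is denoted by $\operatorname{fix}(g)$.

We often use two observations about a finite group $E$. If $|\hat\tau(g)|\le1/|E|$ for all $g\ne1$, then $\tau$ contains every irreducible representation of $E$, by the orthogonality relations. If $\operatorname{fix}(g)\le1/|E|$ for all $g\neq1$, then $E$ has a regular orbit.

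**1.4. Two elementary criteria.**

**Proposition 6.** *(a) If a countable $G$ has a nontrivial IRS, then it is not rigid.*

*(b) Let $E\le G$ be finite and $1\ne g_0\in E$. Suppose that every finite subgroup $F\ge E$ has an action in which $g_0$ acts nontrivially and $E$ has no regular orbit. Then $G$ has a proper confined subgroup.*

*Proof.* (a) Suppose that $\mathbb P(g\in H)=t$ for all $g\neq1$. Average this identity over finite subgroups $L_n\uparrow G$. We obtain $\mathbb E\,[L_n:L_n\cap H]^{-1}\to t$. Since $G$ has no proper subgroup of finite index, $t=\mathbb P(H=G)$. Hence $H$ is trivial whenever it is proper, almost surely.

(b) Let $K_F\le F$ be the stabilizer of a point moved by $g_0$. Let $K$ be a limit point of the net $(K_F)$ in $\{0,1\}^G$. Then $g_0\notin K$, and every conjugate of $K$ meets $E$ nontrivially. ∎

**1.5. The main results.**

**Theorem 7.** *Let $G$ be countable and $G\notin\mathfrak F$. Every character $\chi$ of $G$ is induced from an invariant random pair $(H,\theta)$ such that $\theta=1$ whenever $H=G$. If $\chi$ is indecomposable and $\chi\neq1,\delta_e$, then the pair can be chosen ergodic, with $\{1\}\neq H\neq G$ almost surely.*

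**Theorem 8.** *Let $G$ be countable.*

*(a) $G$ is rigid if and only if every IRS of $G$ is trivial.*

*(b) If $G\notin\mathfrak F$ and $G$ has no alternating cover, then $G$ is rigid. In particular, every countable group of $p$-type is rigid.*

**Theorem 9.** *For $G$ of any cardinality the following are equivalent:*

*(a) $\mathbb CG$ has a nontrivial ideal;*

*(b) $G$ has a proper confined subgroup;*

*(c) $G\in\mathfrak F$, or $G$ has a non-regular alternating cover.*

*For countable $G$, these conditions imply that $G$ is not rigid.*

A nontrivial proper normal subgroup gives a nontrivial ideal. So does the averaging idempotent of a nontrivial finite group. Thus Theorem 9 settles Kaplansky's question in the locally finite case.

**Corollary 10.** *The augmentation ideal of the complex group algebra of a locally finite group is the only nonzero proper ideal if and only if the group is infinite and simple, does not belong to $\mathfrak F$, and has no non-regular alternating cover. This holds for every group of $p$-type.*

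## 2. Realizations of characters and ideals

**2.1. Finitary groups over finite fields.**

**Proposition 11.** *If $G\in\mathfrak F$, then $\mathbb CG$ has a nontrivial ideal and $G$ has a proper confined subgroup. If $G$ is also countable, it has a nontrivial IRS.*

*Proof.* Take $V$ as in Definition 1, fix $g\neq1$ and put $C=|[V,g]|<\infty$. We first find a finite subgroup $F$, generated by $t$ conjugates of $g$, with $|F|>C^{4t}$.

By Kegel's lemma, $g$ has a nontrivial image in arbitrarily large nonabelian simple quotients $S$ of finite subgroups. The size $s$ of its conjugacy class in $S$ is large too, because $s!\ge|S|$. By [LS], there is an absolute constant $c$ such that every element of $S$ is a product of $\lceil c\log|S|/\log s\rceil$ elements of this class. Since $S$ is $2$-generated, it is generated by $t\le(2c+2)\log|S|/\log s$ of them. Their lifts generate the required $F$ once $s$ is large.

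Now $|[V,F]|\le C^t$ and $|V:C_V(F)|\le C^t$. So the $F$-orbits on $V$ have at most $C^t$ points and fall into at most $C^t$ isomorphism types. None of them is regular. Hence the stabilizer in $G$ of a non-fixed vector is proper and confined.

The distinct irreducible constituents of the permutation module $\mathbb C[V]|_F$ have total degree at most $C^{2t}<|F|^{1/2}$. So some irreducible representation of $F$ is missing. Its central idempotent annihilates $\mathbb C[V]$, and the annihilator of $\mathbb C[V]$ is a nontrivial ideal.

If $G$ is countable, we may take $V$ countable. Let $H$ be the stabilizer of a Haar-random point of the compact dual of $V$. Then $\mathbb P(g\in H)=1/C>0$. The subgroup $[V,G]$ is infinite: otherwise $G$ would act trivially on $[V,G]$ and on $V/[V,G]$, and would be abelian. Therefore $\mathbb P(H=G)=0$, and $H$ is a nontrivial IRS. ∎

**2.2. Confined subgroups.**

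**Proposition 12.** *If $G$ has an alternating cover and a proper confined subgroup $K$, then the annihilator of $\mathbb C[G/K]$ is a nontrivial ideal.*

*Proof.* Let $E$ have no regular orbit on $G/K$. Take an alternating section $(L,\Omega)$ in which $E\le L$ acts faithfully and $n=|\Omega|$ is large. Identify $E$ with its image. Let $Q\le\mathrm{Alt}(\Omega)$ be the image of the stabilizer in $L$ of any point of $G/K$. Then $Q$ meets every $\mathrm{Alt}(\Omega)$-conjugate of $E$ nontrivially.

Put $b=|E|^3+|E|$. We claim that every $b$-element set $B\subset\Omega$ contains the support of a nontrivial element of $Q$. Choose an $E$-invariant set $D$ on which $E$ is faithful, with $|E|^3<|D|\le b$. After conjugating $E$ we may assume that $D\subset B$.

Proper subgroups of $\mathrm{Alt}(D)$ have index at least $|D|$. So a random choice gives $h_1,\dots,h_{|E|}\in\mathrm{Alt}(D)$ such that $g^{h_i}\ne g^{h_j}$ for all $i\ne j$ and all $1\neq g\in E$. By the pigeonhole principle, $Q$ contains $g^{h_i}$ and $g^{h_j}$ for some $g\neq1$ and some $i\neq j$. Their quotient is supported in $D$. This proves the claim.

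Order $\Omega$ linearly. Colour each $b$-element set by a nontrivial permutation of $\{1,\dots,b\}$ which, transported to that set in order, belongs to $Q$. By Ramsey's theorem there is $R=R(b)$ such that every $R$-element set contains points $z_1<\dots<z_{b+1}$ all of whose $b$-element subsets have the same colour. Let $i$ be an index moved by this colour, and let $t$ be the transposition $(z_i\,z_{i+1})$. Omitting $z_{i+1}$ gives an element $s\in Q$, and omitting $z_i$ gives $tst\in Q$. Since $s$ moves $z_i$ and fixes $z_{i+1}$, the element $s^{-1}tst$ is a $3$-cycle.

Thus every $R$-element set supports a $3$-cycle of $Q$. The group generated by the $3$-cycles of $Q$ is the product of the alternating groups of its orbits, and it has fewer than $R$ orbits. Hence $Q\ge\mathrm{Alt}(\Omega')$ with $|\Omega'|\ge n/R$.

Let $\lambda$ be a Young diagram with $n$ cells and at most $\lceil\sqrt n\,\rceil$ rows and columns. If $n/R>\sqrt n+1$, the branching rule shows that the representation $\lambda$ has no nonzero $\mathrm{Alt}(\Omega')$-fixed vector. So its irreducible constituents, viewed as representations of $L$, do not occur in $\mathbb C[G/K]$. The annihilator is therefore nonzero. It does not contain the augmentation ideal, since $K\ne G$. ∎

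**Proposition 13.** *If a countable $G$ has a proper confined subgroup $K$, then it has a nontrivial IRS.*

*Proof.* Let $E$ have no regular orbit on $G/K$, and fix $1\neq g_0\in E$. Take finite subgroups $L_n\uparrow G$ containing $E$, and $L_n$-orbits $X_n\subset G/K$ on which $g_0$ moves $a_n>0$ points. For $S\subset L_n$, let $a_n\ell_n(S)$ be the number of points of $X_n$ moved by some element of $S$. Every element of $G$ is a product of conjugates of $g_0$, so $\ell_n(S)$ is bounded in $n$ for each finite $S$.

Let $H_n\le L_n$ be the pointwise stabilizer of a Poisson random subset of $X_n$ of intensity $1/a_n$. Then $\mathbb P(S\subset H_n)=e^{-\ell_n(S)}$. Along a subsequence, $H_n$ converges in law to an IRS $H$.

If $H$ were trivial, then $\ell_n(S)\to1$ for every finite $S\not\subset\{1\}$. Each $1\ne g\in E$ would then move almost all of the points moved by $E$. This would give a regular $E$-orbit, a contradiction. ∎

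## 3. The properties of large finite subgroups

In Sections 3 and 4 we assume that $G\notin\mathfrak F$.

Let $V$ be a finite-dimensional space over $\mathbb F_q$. For $s\in PGL(V)$, let $\nu(s)$ be the codimension of the largest eigenspace of a lift of $s$ over $\overline{\mathbb F}_q$.

Let $E\ne1$ be a finite subgroup. There is a number $C$ such that each element of $E$ is a product of at most $C$ conjugates, in $G$, of any given nontrivial element of $E$. Put $c(E)=1/(C|E|)$.

We write $E\ll_rF$ if $F\ge E$ is finite and perfect, and every homomorphism $\alpha$ on $F$ that is nontrivial on $E$ has the following properties for all $1\neq g\in E$:

1. $\alpha(g)\ne1$ and $|\alpha(F)|>r$.
2. If $\alpha$ maps into $PGL(V)$ with $V$ as above, then $q^{\nu(\alpha(g))}>r$.
3. If $\alpha$ is a linear action on a finite $\mathbb F_p$-space $V$, then $|[V,g]|>r$.
4. If $\alpha$ is an action on a finite set, then $g$ moves more than $r$ points, and at least $c(E)$ times as many points as $E$ moves.

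We abbreviate $\ll_1$ to $\ll$.

**Lemma 14.** *For all $E$ and $r$, every finite perfect subgroup $F$ containing a suitable finite set satisfies $E\ll_rF$.*

*Proof.* Choose a finite subgroup $E_1\ge E$ of order greater than $r$. Put into $F$ the elements needed to express each element of $E_1$ as a product of conjugates of each nontrivial element of $E_1$. Do the same for $E$, with at most $C$ factors. This gives (1) and the last assertion of (4).

Suppose that (2) fails for some $g$. Then every finite subgroup $F\ni g$ has a homomorphism $\alpha_F\colon F\to PGL(V_F)$ with $1<q_F^{\nu(\alpha_F(g))}\le r$. Take an ultrafilter on the finite subgroups which contains all the sets $\{F:F\ge F_0\}$. Along it $q_F=q$ is constant. The ultraproduct is a homomorphism $G\to PGL(V)$ over $\mathbb F_q$ which is nontrivial on $g$. It is therefore injective, and $V$ is infinite-dimensional.

When $\dim V_F>2\nu(\alpha_F(g))$, the eigenvalue with the largest eigenspace is unique, so it lies in $\mathbb F_q$. Hence $g$ lifts to an operator of the form $1+(\text{finite rank})$. The elements with such a lift form a normal subgroup, which must be $G$. These lifts are unique, so they form a linear representation. Thus $G\in\mathfrak F$, a contradiction.

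Property (3) follows from (2) applied to $V\oplus\mathbb F_p$ with trivial second summand. The first assertion of (4) follows from (3), with $2^r$ in place of $r$, applied to the permutation module over $\mathbb F_2$. ∎

Let $\psi$ be an irreducible representation of $\mathrm{Alt}(n)$ occurring in the representation $\lambda$ of the symmetric group. Put $k(\psi)=n-\max(\lambda_1,\lambda_1')$. Then $k(\psi)=0$ only for the trivial representation. A *spin representation* is a representation of the double cover of $\mathrm{Alt}(n)$ in which the central involution acts as $-1$.

**Lemma 15.** *Let $c,\delta>0$ and $e\in\mathbb N$, and let $n$ be large in terms of these. Suppose that $s\in\mathrm{Alt}(n)$ has order at most $e$ and moves at least $cn$ points. Then:*

*(a) $|\hat\psi(s)-\operatorname{fix}(s)^{k(\psi)}|\le\delta$ for every irreducible $\psi$;*

*(b) $|\hat\tau(s)|\le\delta$ for every spin representation $\tau$.*

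*Proof.* (a) For large $n$ the element $s$ has two cycles of equal length, so it commutes with an odd permutation. Hence $\hat\psi(s)$ is the normalized character of $\lambda$ at $s$. We may assume that $\lambda_1\ge\lambda_1'$. Write $k=k(\psi)$.

Roichman's theorem [R] gives absolute constants $b>0$ and $0<q_0<1$ such that, for large $n$, the normalized character of $\lambda$ at a permutation moving $m$ points is at most $\max(\lambda_1/n,\lambda'_1/n,q_0)^{bm}$ in absolute value. So
$$|\hat\psi(s)|\le\max\big(e^{-bck},\,q_0^{bcn}\big),\tag{3.1}$$
where $e^{-bck}$ denotes the exponential. Also $\operatorname{fix}(s)^k\le(1-c)^k$. This proves (a) for $k>k_0$, with $k_0$ depending only on $c$ and $\delta$.

For $k\le k_0$ we use the character polynomial [Mac, I.7]. The character of $\lambda$ is a polynomial in the numbers $m_j$ of $j$-cycles, depending only on $(\lambda_2,\lambda_3,\dots)$. It has degree $k$ when $m_j$ is given weight $j$, and the coefficient of $m_1^k$ is positive. Therefore $\hat\psi(s)=\operatorname{fix}(s)^k+O(1/n)$.

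(b) We may assume that $\tau$ is irreducible. By Schur's degree formula, $\dim\tau\ge2^{n/2-2}$. Each irreducible $\psi$ occurs in $\tau\otimes\bar\tau$ at most $\dim\psi$ times, and $\dim\psi\le n^{k(\psi)}$. So for fixed $k_0$ the constituents with $k(\psi)\le k_0$ take up a vanishing proportion of $\tau\otimes\bar\tau$. Apply (3.1) to the others. ∎

**Lemma 16.** *Given $E$ and $\delta>0$, the following holds for large $r$. Let $E\ll_rF$, let $T$ be a finite nonabelian simple group which is not alternating, and let $\alpha\colon F\to T$ be nontrivial on $E$. Then $|\hat\tau(\alpha(g))|\le\delta$ for all $1\neq g\in E$ and all irreducible projective representations $\tau$ of $T$ with $\dim\tau>1$.*

*Proof.* Since $|T|>r$, the group $T$ is of Lie type over some $\mathbb F_q$. We use two estimates for a nontrivial irreducible linear representation $\psi$ of $T$ and an element $s\neq1$.

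- Gluck [G]: $|\hat\psi(s)|\to0$ as $q\to\infty$, uniformly in $T$, $\psi$ and $s$.
- Larsen–Shalev–Tiep [LST, Theorem 1.2.1]: if $T$ is classical and $\nu(s)\ge N$ on the natural module, then $|\hat\psi(s)|<q^{-\sqrt N/481}$.

If $q$ is large, use the first estimate. If $q$ is bounded, then $T$ is classical of large rank, and $\nu(\alpha(g))$ is large by property (2). Then use the second. This proves the lemma for linear representations.

For a projective $\tau$, apply this to the nontrivial constituents of $\tau\otimes\bar\tau$. The trivial constituent has weight $(\dim\tau)^{-2}$, which is small by Jordan's theorem. ∎

Let $W$ be a representation of a direct product $T\times C$ of finite groups, and put $w=\dim W^T/\dim W$. Decomposing $W$ gives
$$|\hat W(t,c)|\le w+\max_{\psi\neq1}|\hat\psi(t)|,\tag{3.2}$$
where $\psi$ runs over the irreducible representations of $T$. If $W$ is a permutation module in which all $T$-orbits have at least $s$ points, then $w\le1/s$.

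**Lemma 17.** *For every finite perfect $E\neq1$ there is a number $m(E)$ with the following property. Let $E\to\mathrm{Alt}(\Omega)\times C$ be a homomorphism, with $C$ finite, such that $E$ has at least $m(E)$ regular orbits on $\Omega$. Then:*

*(a) every representation of $\mathrm{Alt}(\Omega)\times C$ which is nontrivial on $\mathrm{Alt}(\Omega)$ contains all irreducible representations of $E$;*

*(b) every finite $\mathrm{Alt}(\Omega)\times C$-set on which $\mathrm{Alt}(\Omega)$ acts nontrivially contains a regular $E$-orbit.*

*Proof.* Let $\Delta$ be the union of the regular orbits and put $T=\mathrm{Alt}(\Delta)$. Since $E$ is perfect, it maps into $T\times C'$, where $C'=\mathrm{Alt}(\Omega\setminus\Delta)\times C$. Nontrivial elements of $E$ have no fixed points in $\Delta$. By Lemma 15(a), if $m(E)$ is large, then $|\hat\psi|\le1/(2|E|)$ on these elements for every nontrivial irreducible $\psi$ of $T$. We may also assume that $|\Delta|\ge2|E|$.

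In both cases $T$ acts nontrivially, because $\mathrm{Alt}(\Omega)$ is simple. For (a), apply (3.2) to the orthogonal complement of the $T$-fixed vectors. For (b), apply (3.2) to the set of points moved by $T$, where all $T$-orbits have at least $|\Delta|$ points. ∎

## 4. Primitive groups

In this section $E\neq1$ is a finite perfect subgroup and $\varepsilon>0$. The number $r$ is sufficiently large in terms of $E$ and $\varepsilon$, and
$$E\ll_rF\ll_rF'.\tag{4.1}$$
The outer automorphism group of a finite simple group is solvable. Hence the perfect group $F$ acts on any such group by inner automorphisms.

**4.1. Linear groups.** An irreducible representation, linear or projective, is *primitive* if its space is not a direct sum of two or more nonzero subspaces permuted by the group.

**Proposition 18.** *Let $H\ge F'$ be finite and let $\tau$ be a primitive linear representation of $H$. Then one of the following holds.*

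*(a) $|\hat\tau(g)|\le\varepsilon$ for all $1\neq g\in E$.*

*(b) $\tau|_E$ is a multiple of $\bigotimes_j\sigma_j\circ\alpha_j|_E$. Here the homomorphisms $\alpha_j\colon F\to\mathrm{Alt}(\Omega_j)$ are injective on $E$, and the $\sigma_j$ are nontrivial irreducible linear representations. The family may be empty.*

*Proof.* Let $W$ be the space of $\tau$, with $\dim W>1$. Let $N$ be a minimal normal subgroup of the image of $H$ in $PGL(W)$. By primitivity and Clifford's theorem, $W=W_1\otimes W'$, where $N$ acts irreducibly on $W_1$ and trivially on $W'$. The group $H$ acts projectively on both factors, and its action on $W'$ is again primitive.

Repeating this, we write $\tau=\bigotimes_i\tau_i$ projectively. Each $\tau_i(H)\le PGL(W_i)$ has an irreducible normal subgroup $N_i$ which is either elementary abelian or a direct product of nonabelian simple groups. We have $|\hat\tau|\le|\hat\tau_i|$ for each $i$. Assume that (a) fails.

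*Suppose $N_i$ is elementary abelian.* The lifts $u_a$, $a\in N_i$, are eigenvectors for conjugation by $N_i$ with distinct characters. They form a basis of $\operatorname{End}W_i$. Conjugation by $\tau_i(g)$ permutes the lines $\mathbb Cu_a$. Taking its trace gives
$$|\hat\tau_i(g)|^2\le\frac{|C_{N_i}(g)|}{|N_i|}=\frac1{|[N_i,g]|}.$$
If $F$ acted nontrivially on $N_i$, property (3) for $F\ll_rF'$ would give (a). So $F$ centralizes $N_i$. An element centralizing $N_i$ multiplies the $u_a$ by a character of $N_i$, and therefore belongs to $N_i$. Thus $\tau_i(F)\le N_i$. Since $F$ is perfect, $\tau_i(F)=1$.

*Suppose $N_i=\prod_{j\in J}T_j$ with $T_j$ nonabelian simple.* Then $W_i=\bigotimes_jU_j$, where $U_j$ is an irreducible projective representation of $T_j$ of dimension at least $2$. The group $H$ permutes the factors. An element moving $m$ factors has $|\hat\tau_i|\le2^{-m/2}$. By property (4) for $F\ll_rF'$, the group $F$ must fix every factor.

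So $F$ acts on $T_j$ through a homomorphism $\alpha_j\colon F\to T_j$. The irreducible perfect group $N_i$ has trivial centralizer in $PGL(W_i)$. Hence $\tau_i|_F=\bigotimes_jU_j\circ\alpha_j$ projectively.

Consider an index $j$ for which $\alpha_j$ is nontrivial on $E$. By Lemma 16, $T_j=\mathrm{Alt}(\Omega_j)$ is alternating, and $|\Omega_j|>r$. Let $\Delta_j$ be the set of points moved by $E$. If $U_j$ were a spin representation, so would be its restriction to $\mathrm{Alt}(\Delta_j)$. Property (4) and Lemma 15(b) would then give (a). Hence $U_j$ is a linear representation $\sigma_j$.

We have obtained (b) up to a homomorphism $E\to\mathbb C^\times$. This homomorphism is trivial, since $E$ is perfect. ∎

Let $\mathcal P(E)$ be the set of functions $g\mapsto\mathbb P(g\in K)$ on $E$, where $K$ is a random subgroup of $E$ with conjugation-invariant law. This set is compact and convex, is closed under products, and contains $\delta_e$.

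**Corollary 19.** *In the situation of Proposition 18, $\hat\tau|_E$ is within $\varepsilon$ of $\mathcal P(E)$ in the uniform norm.*

*Proof.* In case (a) use $\delta_e$. In case (b), put $c=c(E)$ and choose $\delta\le c/2$ with $2\delta/c\le\varepsilon$. Let $\Delta_j$ be the set of points moved by $\alpha_j(E)$, and let $f_j(g)$ be the proportion of $\Delta_j$ fixed by $g$.

For each $j$ choose independently an irreducible constituent $\psi_j$ of $\sigma_j|_{\mathrm{Alt}(\Delta_j)}$, with probability equal to the relative dimension of its isotypic component. Then
$$\hat\tau(g)=\mathbb E\prod_j\hat\psi_j(\alpha_j(g)),\qquad\text{and}\qquad \mathbb E\prod_jf_j^{\,k(\psi_j)}\in\mathcal P(E).$$

Let $g\neq1$, and suppose that exactly $m$ of the $\psi_j$ are nontrivial. The other factors equal $1$ in both products. By property (4) and Lemma 15(a), the $m$ remaining pairs of factors differ by at most $\delta$ and have modulus at most $1-c/2$. So the two products differ by at most $m\delta(1-c/2)^{m-1}\le2\delta/c$. ∎

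**4.2. Permutation groups.**

**Proposition 20.** *Let a finite group $L\ge F'$ act primitively on $X$, with $E$ acting nontrivially. Then one of the following holds.*

*(a) $\operatorname{fix}(g)\le\varepsilon$ for all $1\neq g\in E$.*

*(b) There are a subgroup $L'$ with $F\le L'\le L$ and an epimorphism $L'\to\mathrm{Alt}(\Omega)$ which is injective on $E$. Moreover, if $E$ has at least $m(E)$ regular orbits on $\Omega$, then it has a regular orbit on $X$.*

*Proof.* The group $E$ embeds in the image $\bar L\le\mathrm{Sym}(X)$. Let $N$ be a minimal normal subgroup of $\bar L$. It is transitive.

*Case 1: $N$ is abelian.* Then $N$ is regular and equals its own centralizer. The perfect group $F$ has nontrivial image, so it does not centralize $N$. The fixed set of $g$ is empty or is an orbit of $C_N(g)$. Hence $\operatorname{fix}(g)\le1/|[N,g]|<1/r$, and (a) holds.

In the remaining cases $N=\prod_{j\in J}T_j$ with $T_j$ nonabelian simple. Since $\bar L=N\bar L_x$, every point stabilizer $\bar L_x$ is transitive on $J$. Therefore no $T_j$ fixes a point of $X$.

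*Case 2: $F$ acts nontrivially on $J$.* Every $1\ne g\in E$ moves more than $r$ indices. Choose $J_0\subset J$ with $gJ_0\cap J_0=\varnothing$ and $|J_0|\ge r/3$. Put $M=\prod_{j\in J_0}T_j$.

For any $h\in\bar L$, the common fixed points of $h$ and $h^u$ are fixed by $[h,u]$. Averaging over $u\in M$ is an orthogonal projection of $\ell^2(X)$ which preserves the constants. Applying it to the indicator of the fixed set of $h$, we get
$$\operatorname{fix}(h)^2\le\mathbb E_{u\in M}\operatorname{fix}([h,u]).$$
Since $M^g$ commutes with $M$, we have $[[g,u],v]=[u,v]$ for $u,v\in M$. Two applications of the inequality give
$$\operatorname{fix}(g)^4\le\mathbb E_{u,v\in M}\operatorname{fix}([u,v])\le\max_{x\in X}\mathbb P\big([u,v]\in M_x\big).\tag{4.2}$$

Put $K=M_x$ and order $J_0$ linearly. Define
$$K_j^-=T_j\cap K\prod_{i<j}T_i,\qquad K_j^+=T_j\cap K\prod_{i>j}T_i,$$
where $i$ runs over $J_0$. Then $[K_j^-,K_j^+]\le K$. As $T_j$ is perfect and is not contained in $K$, these two subgroups cannot both equal $T_j$. Reversing the order if necessary, we may assume that $K_j^-\neq T_j$ for at least half of the indices $j$.

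The coordinates $y_j$ of $y=[u,v]$ are independent random commutators. The law of a random commutator acts in an irreducible representation $\psi$ as the scalar $(\dim\psi)^{-2}$. For $\psi\neq1$ this is at most $1/4$. So $y_j$ lies in a given coset of a proper subgroup of $T_j$ with probability at most $1/2+1/4$.

Reveal the coordinates from the largest index downwards. Given the $y_i$ with $i>j$, the condition $y\in K$ confines $y_j$ to at most one coset of $K_j^-$. Hence the right side of (4.2) is at most $(3/4)^{r/6}$, and (a) holds.

*Case 3: $F$ fixes every $j\in J$.* Then $F$ acts on $T_j$ through a homomorphism $\alpha_j\colon F\to T_j$. If all the $\alpha_j$ are trivial on $E$, then $E$ centralizes the transitive group $N$. It therefore acts freely, and (a) holds.

Otherwise fix $j$ with $\alpha_j$ nontrivial on $E$. Put $T=T_j$ and $C=C_{\bar L}(T)$. The image of $F$ lies in $T\times C$. Every $T$-orbit has $s$ points with $s!\ge|T|>r$. If $T$ is not alternating, Lemma 16 and (3.2) give (a). If $T=\mathrm{Alt}(\Omega)$, let $L'$ be the preimage of $T\times C$. Then (b) holds by Lemma 17(b). ∎

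## 5. A proof of the main results

**Proof of Theorem 7.** Take finite subgroups $L_n\uparrow G$. Write $\chi|_{L_n}$ as a convex combination of normalized irreducible characters $\hat\pi$. Each $\pi$ is induced from a primitive representation $\tau$ of a subgroup $H$. Choose $\pi$ at random according to its weight, and conjugate $(H,\hat\tau)$ by a uniform element of $L_n$.

This gives a random pair with an $L_n$-invariant law $\mu_n$. By the formula for an induced character, $\int\theta\,d\mu_n=\chi$ on $L_n$. Let $\mu$ be a weak limit point of the $\mu_n$. It is $G$-invariant, and $\int\theta\,d\mu=\chi$.

Let $(G,\theta)$ belong to the support of $\mu$. It is a limit of pairs $(H_i,\hat\tau_i)$ with $\tau_i$ primitive, where $H_i$ eventually contains any given finite subgroup. By Corollary 19, $\theta|_E\in\mathcal P(E)$ for every finite perfect $E\ne1$.

Suppose that the invariant event $\{H=G\}$ has positive probability. Let $\theta_0$ be the conditional mean of $\theta$ on this event. By convexity, $\theta_0|_E\in\mathcal P(E)$ for every such $E$. Choose random subgroups representing $\theta_0$ on perfect subgroups $E_n\uparrow G$, and pass to a limit point in law. We obtain an IRS $K$ with $\theta_0(g)=\mathbb P(g\in K)$.

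On the event $\{H=G\}$ replace the pair by $(K,1_K)$. The new pair is invariant, induces $\chi$, and has $\theta=1$ whenever $H=G$.

Now let $\chi\neq1,\delta_e$ be indecomposable. The invariant events $\{H=G\}$ and $\{H=\{1\}\}$ have conditional means $1$ and $\delta_e$. So both have probability zero. The ergodic decomposition of the pair expresses $\chi$ as an integral of characters. Almost every ergodic component therefore induces $\chi$. ∎

**Proof of Theorem 8.** (a) A nontrivial IRS excludes rigidity by Proposition 6(a). Conversely, suppose that every IRS is trivial. Then $G\notin\mathfrak F$ by Proposition 11, and Theorem 7 shows that $G$ is rigid.

(b) Let $H$ be an IRS, let $g\neq1$ and let $\varepsilon>0$. Since $G$ has no alternating cover, every sufficiently large finite perfect subgroup $E\ni g$ acts faithfully in no alternating section. Fix such an $E$, and choose $F,F'$ as in (4.1) and $F''$ with $F'\ll F''$. By (S) there is a finite subgroup $L\ge F''$ whose quotient by the solvable radical is a direct product of nonabelian simple groups.

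Let $R$ be the normal closure of $E$ in $L$. It is perfect. The map $L\to L/R$ is not injective on $F'$, so it is trivial on $F'$. Thus $F'\le R$.

Every maximal normal subgroup of $R$ contains the solvable radical of $R$. It is therefore the kernel in $R$ of the projection onto one of the simple factors above, and it is normal in $L$. In particular it does not contain $E$. Consequently $E$ acts nontrivially in every nontrivial action of $R$.

Alternative (b) of Proposition 20 is excluded by the choice of $E$. So $\operatorname{fix}(g)\le\varepsilon$ in every primitive action of $R$ on more than one point. Every transitive action on more than one point has such a quotient, so it satisfies the same bound. Apply this to $R/(R\cap H)$. Invariance of the law of $H$ gives
$$\mathbb P(g\in H)\le\mathbb P(R\le H)+\varepsilon\le\mathbb P(E\le H)+\varepsilon .$$
Let $\varepsilon\to0$ and $E\uparrow G$. We obtain $\mathbb P(g\in H)\le\mathbb P(H=G)$ for all $g\neq1$. So $H$ is trivial, and (a) applies. ∎

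**Proof of Theorem 9.** If $G\in\mathfrak F$, all three conditions hold by Proposition 11. Assume that $G\notin\mathfrak F$.

We use one common setting. Given a finite perfect subgroup $E\neq1$, put $\varepsilon=1/|E|$ and fix a finite subgroup $E_1\ge E$ with $[E_1:E]\ge m(E)$. An action with fewer than $m(E)$ regular $E$-orbits has no regular $E_1$-orbit. Given any finite subgroup $F_0\ge E_1$, Lemma 14 provides $F,F',L$ satisfying (4.1) and
$$F_0\ll F,\qquad F'\ll L .$$
Note that an action of $L$ which is trivial on $E$ is trivial on $F'$.

*(a) ⇒ (b).* Let $I$ be a nontrivial ideal. For some finite perfect $E\neq1$ it contains the central idempotent of an irreducible representation $\phi$ of $E$. Since $I$ does not contain the augmentation ideal, $G$ acts faithfully on $\mathbb CG/I$. Choose an irreducible $L$-submodule $\pi$ on which $E$ acts nontrivially. Then $\pi|_E$ does not contain $\phi$. Write $\pi=\operatorname{Ind}_H^L\tau$ with $\tau$ primitive.

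The group $E$ has no regular orbit on $L/H$, since such an orbit would put its regular representation inside $\pi$. Suppose that $E$ acts nontrivially on $L/H$. Then $L/H$ is an $F_0$-set on which $E$ is faithful and $E_1$ has no regular orbit.

Suppose instead that $E$ acts trivially on $L/H$. Then $F'$ lies in every conjugate of $H$. After conjugating $(H,\tau)$ we may assume that $\tau$ is nontrivial on $E$. Since $\tau|_E$ omits $\phi$, alternative (b) of Proposition 18 holds, with a nonempty family. By Lemma 17(a), the group $E$ has fewer than $m(E)$ regular orbits on $\Omega_j$. So $\Omega_j$ is an $F_0$-set on which $E$ is faithful and $E_1$ has no regular orbit.

As $F_0$ is arbitrary, Proposition 6(b) gives a proper confined subgroup.

*(b) ⇒ (c).* Let $K\neq G$ be confined, and let the finite perfect subgroup $E$ have no regular orbit on $G/K$. Choose an $L$-orbit $X\subset G/K$ on which $E$ acts nontrivially. Take a maximal chain of $L$-invariant partitions of $X$. Let $\mathcal B$ be the finest member of the chain whose blocks are all fixed by $E$, and let $\mathcal B'$ be the next finer member. Then $F'$ also fixes every block of $\mathcal B$.

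For some block $B\in\mathcal B$, the group $E$ acts nontrivially on the set $X'$ of blocks of $\mathcal B'$ inside $B$. The stabilizer of $B$ contains $F'$ and acts primitively on $X'$. Moreover, $E$ has no regular orbit on $X'$.

Thus alternative (b) of Proposition 20 holds, and $E$ has fewer than $m(E)$ regular orbits on $\Omega$. The resulting alternating section contains $F$. It is nontrivial on $F_0$, hence faithful on $F_0$, and $E_1$ has no regular orbit in it. Therefore $G$ has a non-regular alternating cover.

*(c) ⇒ (b)* is Proposition 6(b).

*(b) ⇒ (a)* follows from Proposition 12, because (b) implies that $G$ has an alternating cover.

The last assertion of the theorem follows from Propositions 13 and 6(a). ∎
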